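\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[linktocpage=true]{hyperref}

\newcommand{\mC}{\mathbb{C}}
\newcommand{\mN}{\mathbb{N}}
\newcommand{\mT}{\mathbb{T}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calP}{\mathcal{P}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[]{On Runge approximation in nonseparable Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a complex Banach space with open unit ball $B$. Lempert's approximation problem asks whether every holomorphic function on $B$ is a uniform limit on $rB$, $0<r<1$, of entire functions. We answer it affirmatively for $X=L^p(\mu)$, where $1<p<\infty$ and $\mu$ is an arbitrary measure, and for the Schatten classes over a Hilbert space of arbitrary dimension. The functions may take values in any Banach space. The proof splits the Taylor series by a partition of unity on the set of multi-indices, and does not require $X$ to have a basis. We also construct a subspace of $\ell^\infty$ with the metric approximation property in which the approximation fails for every $r>0$.
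\end{abstract}

\maketitle

{\small\tableofcontents}

\section{Introduction}

A holomorphic function on a ball of $\mC^n$ is approximated on each smaller concentric ball by its Taylor polynomials. In an infinite-dimensional Banach space this is no longer so, since a holomorphic function on the unit ball $B$ may be unbounded on $rB$ for some $r<1$. Entire functions can also be unbounded on balls, and Lempert asked whether they can replace the polynomials. The question arose in his work on the $\bar\partial$-equation, and such approximation is an ingredient of his theorems on cohomology vanishing and plurisubharmonic domination \cite{L3,L4}. Discussions of the problem can be found in \cite{L5,M2}.

Lempert gave an affirmative answer for $\ell^1(\Gamma)$, with $\Gamma$ any set \cite{L1}, and for spaces with a countable $1$-unconditional basis \cite{L2}. Patyi \cite{P1} treated $\ell^1$-sums of finite-dimensional spaces, and Josefson \cite{J} found another approach to unconditional bases. Meylan \cite{M1} obtained approximation on some smaller ball for spaces with an unconditional finite-dimensional Schauder decomposition. Patyi later proved domination theorems in separable spaces by methods that bypass the approximation problem \cite{P2,P3}.

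The approximation theorems just listed rely on an unconditional decomposition into finite-dimensional pieces. Large Lebesgue spaces need not have an unconditional basis, even an uncountable one. By a theorem of Enflo and Rosenthal \cite{ER}, if $\mu$ is finite, $1<p<\infty$, $p\ne2$, and $L^p(\mu)$ has density at least $\aleph_\omega$, then it does not even embed in a space with such a basis.

Here we solve the problem for all the spaces $L^p(\mu)$, $1<p<\infty$, with their usual norm and for every $r<1$ (Theorem~\ref{thm:Lp}). This follows from a criterion (Theorem~\ref{thm:general}) which also applies to the Schatten classes. Some hypothesis beyond the existence of good finite rank operators is needed: we construct a space with the metric approximation property, whose dual is an $L^1$-space, in which the answer is negative for every radius (Theorem~\ref{thm:counter}). The problem for general $L^1(\mu)$ and for $\ell^\infty$ is not settled in this paper.

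As in \cite{L1,L2}, we divide the monomials of the Taylor series into a part which is small on $rB$ and a part which is entire, using averages over compact tori. What is new is the way the division is made. Normalised multi-indices are regarded as probability measures, and we construct a partition of unity on them which is finite on tight sets. Its members act on polynomials of degree $m$ with norm at most $e^{\varepsilon m}$, even though the underlying system of vectors need not be unconditional.

Section~\ref{sec:results} gives the definitions and the statements. The partition of unity is constructed in Section~\ref{sec:mult}. The positive results are proved in Sections~\ref{sec:general} and~\ref{sec:examples}, and the counterexample, which is independent of them, is in Section~\ref{sec:counter}.

\section{Basic Definitions and Results}\label{sec:results}

\subsection{The Runge property}

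All Banach spaces are complex, $B$ denotes the open unit ball of $X$, and $\mT$ is the unit circle. We say that $X$ has the {\em Runge property} if for every Banach space $Z$, every holomorphic $f:B\to Z$, and all $r\in(0,1)$, $\varepsilon_0>0$, there is a holomorphic $g:X\to Z$ such that
$$
\sup_{x\in rB}\|f(x)-g(x)\|<\varepsilon_0 .
$$

\begin{theorem}\label{thm:Lp}
For every measure $\mu$ and every $1<p<\infty$, the space $L^p(\mu)$ has the Runge property.
\end{theorem}

\subsection{Admissible systems}

A {\em labelled system} in $X$ consists of a linearly independent family $(e_\gamma)_{\gamma\in\Gamma}$ with dense linear span, a set $\calL$ of {\em letters}, and a finite subset $\hat\gamma\subset\calL$ for each $\gamma\in\Gamma$. For $W\subset\calL$, $\alpha\in\calL$ and $t\in\mT^{\calL}$, define operators on the span by
$$
E_We_\gamma:=\begin{cases}e_\gamma&\text{if }\hat\gamma\subset W,\\0&\text{otherwise,}\end{cases}
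\quad
D_\alpha:=I-E_{\calL\setminus\{\alpha\}},
\quad
R_te_\gamma:=\Big(\prod_{\alpha\in\hat\gamma}t_\alpha\Big)e_\gamma .
$$
Let $X_k$ be the closed span of the $e_\gamma$ with $|\hat\gamma|\le k$. The system is {\em admissible} if the following conditions hold.
\begin{itemize}
\item[(A1)] Every $E_W$ extends to a contraction on $X$, which has finite rank if $W$ is finite.
\item[(A2)] For every $k$ there are $K,q\in[1,\infty)$ such that
$$
\|R_tx\|\le K\|x\|,\qquad\sum_{\alpha\in\calL}\|D_\alpha x\|^q\le K\|x\|^q
$$
for all $x\in X_k$ and $t\in\mT^{\calL}$.
\item[(A3)] For every $k$ and $\eta>0$ there are $k'>k$ and an operator $A$ on $X$ with $\|A\|\le1+\eta$ and $Ae_\gamma=a_\gamma e_\gamma$, where $a_\gamma=1$ if $|\hat\gamma|\le k$ and $a_\gamma=0$ if $|\hat\gamma|>k'$.
\end{itemize}

\begin{theorem}\label{thm:general}
A Banach space with an admissible system has the Runge property.
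\end{theorem}

\begin{proposition}\label{prop:examples}
The following spaces have admissible systems:
\begin{itemize}
\item[(a)] $L^p(\mu)$, for any measure $\mu$ and $1<p<\infty$;
\item[(b)] $\ell^p(\Gamma)$, for any set $\Gamma$ and $1\le p<\infty$;
\item[(c)] the Schatten class $S_p(H)$, for any Hilbert space $H$ and $1\le p<\infty$.
\end{itemize}
\end{proposition}

Theorem~\ref{thm:Lp} follows from these two statements.

\subsection{A space without the Runge property}

\begin{theorem}\label{thm:counter}
There is a closed subspace $X$ of $\ell^\infty$ with the following properties.
\begin{itemize}
\item[(1)] $X$ is the closure of a directed union of subspaces isometric to spaces $\ell^\infty_n$. In particular, it has the metric approximation property.
\item[(2)] For every $r\in(0,1)$ there is a holomorphic $f:B\to\mC$ such that $f-g$ is unbounded on $rB$ for every entire function $g$ on $X$.
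\end{itemize}
\end{theorem}

\subsection{Remarks}

\begin{enumerate}
\item A weaker form of the Runge property asks only for one radius $r>0$ that works for all $f$, see \cite[Hypothesis~1.5]{L4}. By rescaling, this form is preserved by isomorphisms, and by composing with a projection it passes to complemented subspaces. Thus it holds in every complemented subspace of $L^p(\mu)$, $1<p<\infty$, and fails for every equivalent norm on the space of Theorem~\ref{thm:counter}.

\item Property (1) in Theorem~\ref{thm:counter} implies that $X^*$ is isometric to an $L^1$-space, see \cite[Ch.~7]{Lac}. The space is a variant of the Johnson--Lindenstrauss spaces \cite{JL}. Its construction uses the axiom of choice, but no further set-theoretic hypothesis.

\item Our verification of (A3) for $L^p(\mu)$ uses the boundedness of the Walsh projections and the analyticity of the noise semigroup. Both fail for $p=1$ and $p=\infty$, which is why these exponents are excluded.
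\end{enumerate}

\section{Multipliers of Homogeneous Polynomials}\label{sec:mult}

In this section and the next, we fix an admissible system in $X$ and a Banach space $Z$.

\subsection{Preliminaries}

A {\em multi-index} is a finitely supported function $\nu:\Gamma\to\mN\cup\{0\}$. We write
$$
|\nu|:=\sum_\gamma\nu(\gamma),\qquad
\tau_W(\nu):=\sum_{\hat\gamma\not\subset W}\nu(\gamma),\qquad
\nu[\alpha]:=\sum_{\hat\gamma\ni\alpha}\nu(\gamma).
$$
Clearly
\begin{equation}\label{eq:tail}
\tau_W(\nu)\le\sum_{\alpha\notin W}\nu[\alpha].
\end{equation}
A set $\calK$ of nonzero multi-indices is {\em tight} if for every $\delta>0$ there is a finite $S\subset\calL$ such that $\tau_S(\nu)\le\delta|\nu|$ for all $\nu\in\calK$.

Let $Y$ be $X$ or one of the $X_k$, and let $Y^0$ be the linear span of the vectors $e_\gamma$ defining it. Denote by $\calP_n(Y)$ the space of continuous $n$-homogeneous polynomials $Y\to Z$, with the supremum norm over the unit ball. On $Y^0$ such a polynomial has the form
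$$
P\Big(\sum_\gamma z_\gamma e_\gamma\Big)=\sum_{|\nu|=n}p_\nu z^\nu,\qquad p_\nu\in Z.
$$
Conversely, any family $(p_\nu)_{|\nu|=n}$ defines a polynomial on $Y^0$. It extends to an element of $\calP_n(Y)$ if it is bounded on the unit ball of $Y^0$.

For a scalar function $c$ on multi-indices, $cP$ denotes the polynomial with coefficients $c(\nu)p_\nu$. These operations commute. Sums of polynomials are formed coefficientwise, and in all the sums below only finitely many terms contribute to each coefficient. All norm estimates are made on $Y^0$, so that no question of convergence arises.

Write $P(u+v)=\sum_dP^{[d]}(u,v)$, where $P^{[d]}$ is homogeneous of degree $d$ in $v$. For $K\ge1$ and $0<\delta\le1$, set
$$
\kappa(K,\delta):=(1+\delta)(K/\delta)^\delta .
$$
For fixed $K$ this tends to $1$ as $\delta\to0$. Let $P\in\calP_n(Y)$ and $n\le m$. The Cauchy estimate for $\zeta\mapsto P(u+\zeta v)$ on the circle $|\zeta|=\delta/K$ gives
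\begin{equation}\label{eq:cauchy}
\|P^{[d]}(u,v)\|\le\kappa(K,\delta)^m\|P\|
\quad\text{if }\ \|u\|\le1,\ \|v\|\le K,\ d\le\delta m.
\end{equation}

\subsection{Selecting the frequent letters}\label{sec:letters}

Fix $k\in\mN$ and $\eta\in(0,1)$, and take $K,q$ from (A2). Choose $\delta\in(0,\eta]$ so that $\kappa:=\kappa(2K,\delta)$ satisfies $\kappa^4<e^\eta$. For $m,j\in\mN$ and finite $S,U\subset\calL$, consider the indicator functions
\begin{align*}
h_U(\nu)&:=\mathbf 1\big\{\nu[\alpha]\ge m/j\ \text{ for all }\alpha\in U\big\},\\
b_S(\nu)&:=\mathbf 1\Big\{|S|\,m/j+\sum_{\alpha\notin S}\nu[\alpha]\le\delta m\Big\},\\
M_j(\nu)&:=\mathbf 1\Big\{\sum_{\alpha}\min(\nu[\alpha],m/j)\le\delta m\Big\},
\end{align*}
and put $M_0:=0$. The dependence of these functions on $m$, and of $h_U,b_S$ on $j$, is suppressed. If $S\subset U$ and $h_Ub_S\not\equiv0$, then $|U|\le\delta j$. From now on, sums over $U,S$ run over the pairs $S\subset U$ with $|U|\le\delta j$.

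Given $\nu$, let $F:=\{\alpha:\nu[\alpha]\ge m/j\}$. The sum of $(-1)^{|U\setminus S|}$ over all $U$ with $S\subset U\subset F$ equals $1$ if $S=F$, and $0$ otherwise. Since $b_F(\nu)=M_j(\nu)$, it follows that
\begin{equation}\label{eq:moebius}
M_j=\sum_{U,S}(-1)^{|U\setminus S|}h_Ub_S .
\end{equation}
Define
$$
c_{j,U,S}:=(-1)^{|U\setminus S|}\,h_Ub_S\,(1-M_{j-1}).
$$
For each $\nu$, the sequence $M_j(\nu)$ is nondecreasing and eventually equal to $1$. Hence $M_j(1-M_{j-1})=M_j-M_{j-1}$, and
\begin{equation}\label{eq:sumone}
\sum_{j\ge1}\sum_{U,S}c_{j,U,S}=1 .
\end{equation}

\begin{lemma}\label{lem:letters}
Fix $j$. For all sufficiently large $m$, all $n\le m$, and all bounded families $Q_{U,S}\in\calP_n(X_k)$,
$$
\Big\|\sum_{U,S}c_{j,U,S}\,Q_{U,S}\Big\|\le e^{\eta m}\sup_{U,S}\|Q_{U,S}\| .
$$
\end{lemma}

\begin{proof}
The constants $C$ below depend only on $j,K,q$.

Let $V\subset\calL$. Suppose that $c(\nu)=0$ whenever $\sum_{\alpha\in V}\nu[\alpha]>\delta m$, and that
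$$
c(\nu)=\int\prod_{\alpha\in V}t_\alpha^{\nu[\alpha]}\,d\sigma(t),
$$
where $\sigma$ is a complex measure on a finite-dimensional subtorus of $\mT^{\calL}$ on which $t_\alpha=1$ for $\alpha\notin V$. With $E:=E_{\calL\setminus V}$, a comparison of coefficients using \eqref{eq:tail} shows that
$$
(cP)(x)=\sum_{d\le\delta m}\int P^{[d]}\big(Ex,R_t(I-E)x\big)\,d\sigma(t),\qquad x\in X_k^0 .
$$
By (A1), (A2) and \eqref{eq:cauchy},
\begin{equation}\label{eq:torus}
\|cP\|\le(m+1)\kappa^m\|\sigma\|\,\|P\|,\qquad P\in\calP_n(X_k).
\end{equation}

The indicator function of $\{0,\dots,N\}$ is $l\mapsto\int_{\mT}t^l\sum_{i=0}^Nt^{-i}\,dt$, where $dt$ is the normalised Haar measure. So \eqref{eq:torus} applies to $b_S$, with $V=\calL\setminus S$, the diagonal circle in $\mT^V$, and $\|\sigma\|\le m+1$. For $|V|\le\delta j$ it also applies to
$$
l_V(\nu):=\mathbf 1\{\nu[\alpha]<m/j\text{ for all }\alpha\in V\},
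$$
with the torus $\mT^V$ and $\|\sigma\|\le(m+1)^j$. As $h_U=\sum_{V\subset U}(-1)^{|V|}l_V$, we obtain
\begin{equation}\label{eq:single}
\|h_Ub_SP\|\le Cm^C\kappa^{2m}\|P\| .
\end{equation}

To sum over $U$, let $G:=h_Ub_SP$, let $x\in X_k^0$ with $\|x\|\le1$, and put $s_\alpha:=m\|D_\alpha x\|$. For $\alpha\in U$, the polynomial
$$
\zeta\mapsto G\big((I-D_\alpha)x+\zeta D_\alpha x\big)
$$
vanishes to order at least $m/j$ at $0$. Since $I-D_\alpha$ is a contraction, its norm is at most $(1+1/m)^m\|G\|\le e\|G\|$ when $|\zeta|s_\alpha\le1$. If $m\ge qj^2$, then $m/j\ge q|U|$, and the Schwarz lemma for the letter $\alpha\in U$ with the smallest $s_\alpha$ yields
$$
\|G(x)\|\le e\|G\|\prod_{\alpha\in U}s_\alpha^q .
$$
(This is trivial if $U=\emptyset$ or if all these $s_\alpha$ are at least $1$.) By (A2),
$$
\sum_{U,S}\prod_{\alpha\in U}s_\alpha^q\le2^j(1+Km^q)^j .
$$
Together with \eqref{eq:single}, this gives, for $m\ge qj^2$,
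\begin{equation}\label{eq:summed}
\Big\|\sum_{U,S}h_Ub_SQ_{U,S}\Big\|\le Cm^C\kappa^{2m}\sup_{U,S}\|Q_{U,S}\| .
\end{equation}
By \eqref{eq:moebius} and \eqref{eq:summed} for $j-1$, the multiplier $1-M_{j-1}$ has norm at most $Cm^C\kappa^{2m}$. Applying \eqref{eq:summed} to the polynomials $\pm(1-M_{j-1})Q_{U,S}$, we get the required inequality with the constant $Cm^C\kappa^{4m}$. This is at most $e^{\eta m}$ for large $m$.
\end{proof}

\subsection{A partition of unity on the multi-indices}

\begin{proposition}\label{prop:partition}
For every $\varepsilon\in(0,1)$ there are a set $\Lambda=\bigsqcup_{n\in\mN}\Lambda_n$, finite sets $S(\lambda)\subset\calL$, and scalar functions $g_\lambda$, $\lambda\in\Lambda$, on the nonzero multi-indices, with the following properties.
\begin{itemize}
\item[(i)] If $g_\lambda(\nu)\ne0$, then $\tau_{S(\lambda)}(\nu)\le\varepsilon|\nu|$.
\item[(ii)] On each tight set, all but finitely many $g_\lambda$ vanish identically, and $\sum_\lambda g_\lambda=1$.
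\item[(iii)] For each $n$, all sufficiently large $m$, and all bounded families $Q_\lambda\in\calP_m(X)$,
$$
\Big\|\sum_{\lambda\in\Lambda_n}g_\lambda Q_\lambda\Big\|\le e^{\varepsilon m}\sup_{\lambda\in\Lambda_n}\|Q_\lambda\| .
$$
\end{itemize}
\end{proposition}

\begin{proof}
Choose $\eta\in(0,\varepsilon/2]$ so that $\rho:=(1+\eta)\kappa(3,\eta)$ satisfies $\rho^2e^\eta<e^\varepsilon$. By (A3) there are integers $n_0<n_1<\cdots$ and diagonal operators $A_k$, $k\ge1$, of norm at most $1+\eta$, such that the eigenvalue $a_k(\gamma)$ of $A_k$ equals $1$ if $|\hat\gamma|\le n_{k-1}$, and $0$ if $|\hat\gamma|>n_k$.

For a function $c$ on multi-indices and for $|\nu|=m$, put
\begin{equation}\label{eq:Tk}
T_k[c](\nu):=\sum_{\substack{\xi\le\nu\\|\nu-\xi|\le\eta m}}\binom{\nu}{\xi}a_k^{\xi}(1-a_k)^{\nu-\xi}\,c(\xi).
\end{equation}
Only those $\xi$ which are supported on $\{|\hat\gamma|\le n_k\}$ contribute. For $P\in\calP_m(X)$ and $x\in X^0$, the binomial formula gives
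\begin{equation}\label{eq:Tkop}
(T_k[c]P)(x)=\sum_{d\le\eta m}(cP_{d,x})(A_kx),
\quad
P_{d,x}(u):=P^{[d]}\big(u,(I-A_k)x\big).
\end{equation}
Here $P_{d,x}$ is regarded as an element of $\calP_{m-d}(X_{n_k})$. If $\|x\|\le1$, then $\|P_{d,x}\|\le\kappa(3,\eta)^m\|P\|$ by \eqref{eq:cauchy}.

Set $B_k:=T_k[1]$ and $B_0:=0$. By \eqref{eq:Tkop}, $B_k$ has norm at most $(m+1)\rho^m$ on $\calP_m(X)$. Let $\omega_k(\nu):=\sum_{|\hat\gamma|>n_k}\nu(\gamma)$. Every nonzero term of the unrestricted binomial sum corresponding to \eqref{eq:Tk} satisfies $\omega_k(\nu)\le|\nu-\xi|\le\omega_{k-1}(\nu)$. Therefore
$$
B_k(\nu)=1\ \text{ if }\omega_{k-1}(\nu)\le\eta m,
\qquad
B_k(\nu)=0\ \text{ if }\omega_k(\nu)>\eta m .
$$
In particular $B_k=1$ wherever $B_{k-1}\ne0$, so that
\begin{equation}\label{eq:telescope}
(1-B_{k-1})B_k=B_k-B_{k-1}.
\end{equation}

Let $c^k_{j,U,S}$ be the functions of Section~\ref{sec:letters} for the space $X_{n_k}$ and the number $\eta$, with the corresponding $\delta_k\le\eta$. For $\lambda=(k,j,U,S)$, define
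$$
g_\lambda:=(1-B_{k-1})\,T_k[c^k_{j,U,S}],\qquad S(\lambda):=S,
$$
where the parameter $m$ equals $|\nu|$ when the function is evaluated at $\nu$. The classes $\Lambda_n$ are obtained by fixing the pair $(k,j)$.

\smallskip\noindent
(i) If $g_\lambda(\nu)\ne0$, there is a $\xi\le\nu$ with $|\nu-\xi|\le\eta m$ and $b_S(\xi)=1$. By \eqref{eq:tail}, $\tau_S(\nu)\le\delta_km+\eta m\le\varepsilon m$.

\smallskip\noindent
(ii) Let $\calK$ be tight. For all large $k$ we have $\omega_{k-2}(\nu)\le\eta|\nu|$ on $\calK$, and so $B_{k-1}=1$ there. Thus only finitely many $k$ occur.

Fix $k$, and choose a finite $S_0$ with $n_k\tau_{S_0}(\nu)\le\delta_k|\nu|/2$ on $\calK$. If $\nu\in\calK$ and $\xi$ contributes to \eqref{eq:Tk}, then
$$
\sum_\alpha\min(\xi[\alpha],m/j)\le|S_0|\,m/j+\delta_km/2 .
$$
Hence $M_{j-1}(\xi)=1$ for all $j$ beyond a bound independent of $\nu$ and $\xi$, and only finitely many $j$ occur.

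Fix also $j$, and choose a finite $S_1$ with $\tau_{S_1}(\nu)<|\nu|/j$ on $\calK$. Then $h_U(\xi)=0$ unless $U\subset S_1$, so only finitely many pairs $U,S$ occur. Finally, \eqref{eq:sumone} and \eqref{eq:telescope} give $\sum_\lambda g_\lambda=\sum_k(B_k-B_{k-1})=1$.

\smallskip\noindent
(iii) Fix $k,j$. Apply \eqref{eq:Tkop} to the polynomials $(1-B_{k-1})Q_\lambda$, and then Lemma~\ref{lem:letters} for each $d$ and $x$. For large $m$ this gives the inequality with the constant $2(m+1)^2\rho^{2m}e^{\eta m}$, which is eventually at most $e^{\varepsilon m}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:general}}\label{sec:general}

\subsection{An auxiliary result}

We use the following standard fact, see \cite[Thm.~5.2]{BS}. If a series $\sum_mQ_m$ of continuous $m$-homogeneous polynomials converges at every point of a Banach space, then its sum is holomorphic.

\begin{lemma}\label{lem:entire}
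Let $Q_m\in\calP_m(X)$, $m\ge1$, satisfy $\|Q_m\|\le C^m$. Suppose that for each tight set $\calK$, and all sufficiently large $m$, the coefficients of $Q_m$ vanish on $\calK$. Then $\sum_mQ_m$ is holomorphic on $X$.
\end{lemma}

\begin{proof}
Let $x\in X$. By (A1) and the density of $X^0$, there are finite sets $S_1\subset S_2\subset\cdots$ with $\|x-E_{S_l}x\|\le4^{-l}$. Put
$$
x_L(\zeta):=E_{S_1}x+\sum_{l=1}^L\zeta^l(E_{S_{l+1}}-E_{S_l})x\in X^0 .
$$
Then $\|x_L(\zeta)\|\le\|x\|+2$ for $|\zeta|\le2$, and $x_L(1)\to x$. The monomial $z^\nu$, evaluated at $x_L(\zeta)$, is either zero or a constant multiple of $\zeta^{w(\nu)}$, where $w(\nu):=\sum_{l\ge1}\tau_{S_l}(\nu)$.

Given $N$, the set $\{\nu\ne0:w(\nu)\le N|\nu|\}$ is tight, because $l\,\tau_{S_l}(\nu)\le w(\nu)$. So for all large $m$ and all $L$, the polynomial $Q_m(x_L(\zeta))$ vanishes to order at least $Nm$ at $\zeta=0$. Applying the Schwarz lemma and letting $L\to\infty$, we obtain
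$$
\|Q_m(x)\|\le2^{-Nm}C^m(\|x\|+2)^m .
$$
As $N$ is arbitrary, the series converges at $x$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:general}}

Let $f=\sum_mP_m$ be the Taylor expansion at $0$ of a holomorphic $f:B\to Z$. It converges at each point of $B$. Since $f$ is bounded near $0$, we have $\|P_m\|\le C^m$ for $m\ge1$ and some $C$. Given $r\in(0,1)$, choose $\varepsilon>0$ with $re^{3\varepsilon}<1$, and then $\varepsilon_i\in(0,1)$ with
\begin{equation}\label{eq:budget}
\sum_{i\ge1}\big(\varepsilon_i+\log\kappa(4,\varepsilon_i)\big)\le\varepsilon .
\end{equation}
Let $(g^i_\lambda)_{\lambda\in\Lambda^i}$, $\Lambda^i=\bigsqcup_n\Lambda^i_n$, be given by Proposition~\ref{prop:partition} for $\varepsilon_i$.

A {\em node} is a finite sequence $\sigma=(\lambda_1,\dots,\lambda_i)$ with $i\ge1$ and $\lambda_l\in\Lambda^l$. Writing $S_l:=S(\lambda_l)$, we associate with it
\begin{gather*}
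g_\sigma:=\prod_{l\le i}g^l_{\lambda_l},\qquad
H_\sigma:=\prod_{l\le i}\frac{I+E_{S_l}}2,\\
\pi_\sigma(\nu):=\prod_{l\le i}2^{\tau_{S_l}(\nu)}\,\mathbf 1\{\tau_{S_l}(\nu)\le\varepsilon_l|\nu|\}.
\end{gather*}
Composition with $H_\sigma$ multiplies the coefficient of $z^\nu$ by $\prod_l2^{-\tau_{S_l}(\nu)}$. So Proposition~\ref{prop:partition}(i) implies that
\begin{equation}\label{eq:factor}
g_\sigma P_m=g_\sigma\pi_\sigma(P_m\circ H_\sigma).
\end{equation}
The $l$th factor of $\pi_\sigma$ sends $P\in\calP_m(X)$ to the polynomial
$$
x\mapsto\sum_{d\le\varepsilon_lm}P^{[d]}\big(E_{S_l}x,2(I-E_{S_l})x\big).
$$
Hence, by \eqref{eq:cauchy},
\begin{equation}\label{eq:pi}
\|\pi_\sigma P\|\le(m+1)^i\prod_{l\le i}\kappa(4,\varepsilon_l)^m\,\|P\| .
\end{equation}

Call $\sigma$ {\em good} if $\|P_m\circ H_\sigma\|\le e^{\varepsilon m}$ for all sufficiently large $m$.

\begin{lemma}\label{lem:good}
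Every infinite sequence $(\lambda_1,\lambda_2,\dots)$, $\lambda_l\in\Lambda^l$, has a good initial segment.
\end{lemma}

\begin{proof}
By (A1), the set
$$
Y:=\Big\{\sum_{l\ge1}2^{-l}x_l:\ x_l\in\overline B\cap E_{S_l}X\Big\}
$$
is a compact balanced subset of $\overline B$. For $\sigma=(\lambda_1,\dots,\lambda_i)$ we have
$$
H_\sigma=2^{-i}I+\sum_{l\le i}2^{-l}E_{S_l}\prod_{l<l'\le i}\frac{I+E_{S_{l'}}}2,
$$
and so $H_\sigma(B)\subset Y+2^{-i}B$. The function $f$ is bounded on a neighbourhood of the compact set $e^{-\varepsilon/2}Y\subset B$. Thus, for large $i$, it is defined and bounded by some $M$ on the balanced set $e^{-\varepsilon/2}(Y+2^{-i}B)$. The Cauchy estimate gives $\|P_m\circ H_\sigma\|\le Me^{\varepsilon m/2}$.
\end{proof}

Let $\Sigma$ be the set of good nodes having no good proper initial segment. We claim that on each tight set $\calK$,
\begin{equation}\label{eq:tree}
\text{only finitely many $g_\sigma$, $\sigma\in\Sigma$, are nonzero, and }\sum_{\sigma\in\Sigma}g_\sigma=1 .
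\end{equation}
Indeed, consider the nodes which have no good proper initial segment, and none of whose factors $g^l_{\lambda_l}$ vanishes identically on $\calK$. Together with the empty sequence they form a tree. It is finitely branching by Proposition~\ref{prop:partition}(ii), and has no infinite branch by Lemma~\ref{lem:good}. By K\"onig's lemma it is finite. Now start from $1=\sum_\lambda g^1_\lambda$, and repeatedly replace a term $g_\sigma$, where $\sigma$ has length $i$ and is not good, by $\sum_\lambda g_\sigma g^{i+1}_\lambda$. On $\calK$ this process ends after finitely many steps, which proves \eqref{eq:tree}.

The {\em type} of $\sigma\in\Sigma$ consists of its length $i$, the classes $\Lambda^l_{n_l}$ containing its entries, and the least $m_0\in\mN$ such that $\|P_m\circ H_\sigma\|\le e^{\varepsilon m}$ for all $m\ge m_0$. There are countably many types. Let $\Sigma=\bigsqcup_{n\in\mN}\Sigma_n$ be the corresponding partition, with empty classes allowed.

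Fix $n$, and let $i$ be the length of the nodes in $\Sigma_n$. Apply Proposition~\ref{prop:partition}(iii) successively to the sums over $\lambda_i,\dots,\lambda_1$. The initial family consists of the polynomials $\pi_\sigma(P_m\circ H_\sigma)$ for $\sigma\in\Sigma_n$, and of $0$ for the other nodes. By \eqref{eq:budget}, \eqref{eq:factor} and \eqref{eq:pi}, there is an $m_n$ such that
$$
\Big\|\sum_{\sigma\in\Sigma_n}g_\sigma P_m\Big\|\le(m+1)^ie^{2\varepsilon m}\le e^{3\varepsilon m},\qquad m\ge m_n .
$$
Choose integers $0\le N(m)\le m$, tending to infinity, such that $m\ge m_n$ for all $n\le N(m)$. For $m\ge1$, set
$$
F_m:=\sum_{n\le N(m)}\ \sum_{\sigma\in\Sigma_n}g_\sigma P_m,\qquad Q_m:=P_m-F_m .
$$
Then $\|F_m\|\le me^{3\varepsilon m}$, so that $\|Q_m\|$ grows at most exponentially. By \eqref{eq:tree}, the coefficients of $Q_m$ vanish on any given tight set once $m$ is large. Lemma~\ref{lem:entire} shows that, for every $M\ge1$,
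$$
g:=\sum_{m<M}P_m+\sum_{m\ge M}Q_m
$$
is holomorphic on $X$. On $rB$ we have
$$
\|f-g\|\le\sum_{m\ge M}m\,(re^{3\varepsilon})^m,
$$
which is less than any given $\varepsilon_0>0$ if $M$ is large.
\hfill$\Box$

\section{Proof of Proposition~\ref{prop:examples}}\label{sec:examples}

\subsection{Auxiliary results}

For a set $J$, equip $\{-1,1\}^J$ with its Haar probability measure. The Walsh functions are $w_F(x):=\prod_{\alpha\in F}x_\alpha$, where $F\subset J$ is finite. Let $\Pi_n$ be the Walsh projection onto the span of the $w_F$ with $|F|=n$, and let $T_sw_F:=e^{-s|F|}w_F$, $s>0$. We use three classical results, valid for $1<p<\infty$.

\begin{itemize}
\item[(F1)] Every $L^p(\mu)$ is isometrically isomorphic to an $\ell^p$-sum of spaces $L^p(\{-1,1\}^{J_i})$, $i\in I_0$, where the sets $J_i$ may be empty. This follows from Maharam's theorem, see \cite[Ch.~5]{Lac}.

\item[(F2)] There is a constant $c=c(p)$ such that the $L^p$ and $L^2$ norms are $c^k$-equivalent on the span of the $w_F$ with $|F|\le k$, and $\|\Pi_n\|_{L^p\to L^p}\le c^n$. The first assertion is due to Bonami \cite{Bon}. The second follows from it for $p\ge2$, and then by duality for $p<2$.

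\item[(F3)] Each $T_s$ is a contraction on $L^p$, and $s\mapsto T_s$ extends to a bounded holomorphic operator-valued function on a sector around $(0,\infty)$. The sector and the bound depend only on $p$. This is Stein's theorem on symmetric contraction semigroups \cite[Ch.~III, \S2]{St}.
\end{itemize}

The connection between analyticity of this semigroup and the projections $\Pi_n$, used in the verification of (A3) below, is familiar from Pisier's work \cite{Pis}.

\subsection{Proof of Proposition~\ref{prop:examples}}

(a) By (F1), we may assume that $X$ is the $\ell^p$-sum of the spaces $L^p(\{-1,1\}^{J_i})$, $i\in I_0$. Write $x=(x_i)$ accordingly. Let $\calL$ be the disjoint union of $I_0$ and all the $J_i$. For $\gamma=(i,F)$, let $e_\gamma$ be $w_F$ placed in the $i$th summand, and put $\hat\gamma:=\{i\}\cup F$.

The operator $E_W$ annihilates the summands with $i\notin W$. On the others it is the conditional expectation with respect to the coordinates in $W\cap J_i$. This gives (A1).

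On each summand, $R_t$ is an isometry for the $L^2$ norm. So (F2) bounds it uniformly on $X_k$. For $x\in X_k$, Parseval's identity gives
$$
\sum_{\alpha\in\{i\}\cup J_i}\|D_\alpha x_i\|_2^2\le k\|x_i\|_2^2 .
$$
With $q:=\max(2,p)$, it follows from (F2) that
$$
\sum_{\alpha\in\calL}\|D_\alpha x\|^q\le C\sum_{i\in I_0}\|x_i\|_p^q\le C\|x\|^q,
$$
where $C=C(k,p)$. This gives (A2).

To prove (A3), let $\Pi_n$ and $T_s$ act on $X$ summand by summand. Let $\mathscr M$ be the closed linear span of the $\Pi_n$ in the Banach space $\mathscr B(X)$ of bounded operators. If $ce^{-s}<1$, then by (F2) the series $T_s=\sum_ne^{-sn}\Pi_n$ converges in norm, and so $T_s\in\mathscr M$. By (F3), the image of $T_s$ in $\mathscr B(X)/\mathscr M$ is a real analytic function of $s>0$. Since it vanishes for large $s$, we conclude that $T_s\in\mathscr M$ for all $s>0$.

Given $k$ and $\eta$, choose $s>0$ such that
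$$
\sum_{n\le k}(1-e^{-sn})\|\Pi_n\|<\eta/2 .
$$
Approximate $T_s$ in norm, to within $\eta'$, by a finite sum $\sum_na_n\Pi_n$. Then $|a_n-e^{-sn}|\le\eta'$ whenever $\Pi_n\ne0$. Replace $a_n$ by $1$ for $n\le k$. If $\eta'$ is small enough, the resulting operator $A$ has norm at most $1+\eta$, and it satisfies (A3).

\smallskip
(b) Take the unit vectors, with $\calL=\Gamma$ and $\hat\gamma=\{\gamma\}$. The conditions hold with $K=1$, $q=p$ and $A=I$.

\smallskip
(c) Take the matrix units with respect to an orthonormal basis of $H$. The letters are the rows and the columns, and the label of a matrix unit consists of its row and its column. Then $E_W$ is a two-sided multiplication by diagonal projections, and $R_t$ by diagonal unitaries. We can take $A=I$. For $q=\max(2,p)$, the sum over the rows satisfies
$$
\sum_\alpha\|D_\alpha x\|^q=\sum_\alpha\big((xx^*)_{\alpha\alpha}\big)^{q/2}\le\operatorname{tr}\,(xx^*)^{q/2}\le\|x\|_{S_p}^q ,
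$$
and the same holds for the columns.
\hfill$\Box$

\section{Proof of Theorem~\ref{thm:counter}}\label{sec:counter}

\subsection{Construction of the space}

Let $\mathscr T$ be the disjoint union of copies $\mathscr T_k$, $k\in\mN$, of the dyadic tree. A {\em branch} is an infinite branch of one of the $\mathscr T_k$, regarded as a set of vertices. Distinct branches have finite intersection. We identify $\ell^\infty$ with $\ell^\infty(\mathscr T\times\{1,2\})$, write its elements as pairs $x=(x_1,x_2)$ of functions on $\mathscr T$, and let $c_0$ be the corresponding subspace.

For a branch $b\subset\mathscr T_k$, a number $\theta\in\mC$ and $n\in\mN\cup\{\infty\}$, define $v_{b,n}(\theta)\in\ell^\infty$ to be $(1/k,\theta)$ at the vertices of $b$ of height at most $n$, and $(0,0)$ elsewhere.

Let $\mathscr Q$ be the set of all sequences $\mathbf q=(q_m)_{m\ge1}$, where $q_m$ is a continuous $m$-homogeneous scalar polynomial on $c_0$. As $c_0$ is separable, $\mathscr Q$ has the cardinality of the continuum. For each $k$, we can therefore partition the branches of $\mathscr T_k$ into uncountable sets $\mathscr S_{k,\mathbf q}$, $\mathbf q\in\mathscr Q$.

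Fix a free ultrafilter $\mathscr U$ on $\mN$. For $b\in\mathscr S_{k,\mathbf q}$, set
$$
q_{m,b}(\theta):=\lim_{n\to\mathscr U}q_m\big(v_{b,n}(\theta)\big).
$$
This is a polynomial in $\theta$ of degree at most $m$. If there is a $\theta\in\mT$ such that
\begin{equation}\label{eq:bad}
\limsup_{m\to\infty}|q_{m,b}(\theta)|^{1/m}\ge\tfrac12,
\end{equation}
let $\theta_b$ be one such number. Otherwise put $\theta_b:=1$. Let $x_b:=v_{b,\infty}(\theta_b)$, and let $X$ be the closed linear span of $c_0$ and all the $x_b$.

For finitely many distinct branches $b$ and scalars $a_b$, we have
\begin{equation}\label{eq:quotient}
\operatorname{dist}\Big(\sum_ba_bx_b,\ c_0\Big)=\max_b|a_b| .
\end{equation}

\subsection{Proof of part (1)}

Take finitely many branches, and a finite set $G\subset\mathscr T$ containing all their pairwise intersections. Consider the unit vectors supported over $G$, together with the restrictions of the chosen $x_b$ to $\mathscr T\setminus G$. These vectors lie in $X$, have norm one, and have disjoint supports. Hence they span a space isometric to some $\ell^\infty_n$. Such subspaces form a directed family with dense union. By the Hahn--Banach theorem, each is the range of a projection of norm one, and these projections converge pointwise to the identity.
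\hfill$\Box$

\subsection{Proof of part (2)}

We use two facts about $c_0$. It is complemented in every separable Banach space containing it \cite{Sob}. Also, each continuous scalar polynomial on $c_0$ is a uniform limit, on bounded sets, of polynomials in finitely many continuous linear functionals \cite{Bog,Pel}.

\begin{lemma}\label{lem:countable}
Let $Q$ be a continuous scalar polynomial on $X$. For all but countably many branches $b$,
$$
Q(x_b)=\lim_{n\to\mathscr U}Q\big(v_{b,n}(\theta_b)\big).
$$
\end{lemma}

\begin{proof}
Otherwise the two sides differ by more than some $\delta>0$ for distinct branches $b_1,b_2,\dots$. Choose $n_i$ so large that the part of $b_i$ above height $n_i$ misses $b_1,\dots,b_{i-1}$, and so that $w_i:=x_{b_i}-v_{b_i,n_i}(\theta_{b_i})$ satisfies
\begin{equation}\label{eq:gap}
|Q(x_{b_i})-Q(x_{b_i}-w_i)|>\delta .
\end{equation}
The $w_i$ have norm one and disjoint supports, so they tend weakly to $0$.

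Let $X'$ be the closed span of $c_0$ and the $x_{b_i}$. It is separable, and $X'/c_0$ is isomorphic to $c_0$ by \eqref{eq:quotient}. By the first fact, $X'$ is isomorphic to $c_0$. By the second, the left-hand side of \eqref{eq:gap} tends to $0$, a contradiction.
\end{proof}

Let $r\in(0,1)$, and fix an integer $k>1/r$. For $s\in\mathscr T_k$, put $\varphi_s(x):=kx_1(s)$. Then $\|\varphi_s\|=k$, while
\begin{equation}\label{eq:limsup}
\limsup_{s\to\infty}|\varphi_s(x)|\le\|x\|,\qquad x\in X,
\end{equation}
where $s\to\infty$ means that $s$ leaves every finite subset of $\mathscr T_k$. Indeed, on the linear span of $c_0$ and the $x_b$ this follows from \eqref{eq:quotient}, and it extends to $X$ by continuity.

Choose an injection $s\mapsto m(s)$ of $\mathscr T_k$ into $\mN$, and define
$$
f(x):=\sum_{s\in\mathscr T_k}\varphi_s(x)^{m(s)} .
$$
By \eqref{eq:limsup}, each $x\in B$ has a neighbourhood on which all but finitely many $|\varphi_s|$ are bounded by one constant less than $1$. Thus the series converges locally uniformly, and $f$ is holomorphic on $B$.

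Suppose that $g=\sum_mQ_m$ is entire and that $|f-g|\le M$ on $rB$. There is a $C$ with $\|Q_m\|\le C^m$ for $m\ge1$, and the Cauchy estimate gives
\begin{equation}\label{eq:close}
\big\|Q_{m(s)}-\varphi_s^{m(s)}\big\|\le Mr^{-m(s)},\qquad s\in\mathscr T_k .
\end{equation}
Let $\mathbf q:=(Q_m|_{c_0})_{m\ge1}$. Since $\mathscr S_{k,\mathbf q}$ is uncountable, Lemma~\ref{lem:countable} provides a branch $b\in\mathscr S_{k,\mathbf q}$ such that
\begin{equation}\label{eq:agree}
Q_m(x_b)=q_{m,b}(\theta_b)\quad\text{for all }m\ge1 .
\end{equation}

Let $s\in b$. For large $n$, the vector $v_{b,n}(0)$ has norm $1/k$, and $\varphi_s$ takes the value $1$ on it. By \eqref{eq:close},
$$
|q_{m(s),b}(0)-1|\le M(kr)^{-m(s)},
$$
which tends to $0$ as $s$ runs along $b$. The functions
$$
u_s:=\frac1{m(s)}\log|q_{m(s),b}|
$$
are bounded above by $\log C$ on $\mT$, and $\int_{\mT}u_s\ge u_s(0)\to0$ by subharmonicity. Fatou's lemma gives $\int_{\mT}\limsup_{s\in b}u_s\ge0$. Hence some $\theta\in\mT$ satisfies \eqref{eq:bad}, and by construction so does $\theta_b$. In view of \eqref{eq:agree},
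$$
\limsup_{m\to\infty}|Q_m(x_b)|^{1/m}\ge\tfrac12 .
$$
This is impossible, because the numbers $Q_m(x_b)$ are the Taylor coefficients of the entire function $\zeta\mapsto g(\zeta x_b)$.
\hfill$\Box$

\end{document}
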